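\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,hyperref}

\numberwithin{equation}{subsection}
\newtheorem{introthm}{Theorem}[section]
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{fact}[equation]{Fact}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\A}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}

\begin{document}

\title{Topological realization and countable sections\\ for Borel groupoids with an invariant measure class}
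\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a Borel equivalence relation has a complete countable Borel section whenever each of its classes can be equipped, in a Borel way, with a measure class. This answers a question of Kechris from 1992, and removes the exceptional null set from a theorem of Ramsay. It also yields an intrinsic characterization of the orbit equivalence relations of locally compact Polish groups.

These results come from a Mackey--Weil theorem for standard Borel groupoids. Every such groupoid with a quasi-invariant Borel system of measures has a Borel Haar system, as well as a Polish groupoid topology which is locally compact over each compact set of objects. No objects are discarded. The proof adapts Chen's method of topological realization via quantifiers, with measure in place of Baire category.
\end{abstract}

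\tableofcontents

\section{Introduction}

A measure class is often enough to reconstruct a topology. The model result is due to Weil \cite{Weil} and Mackey \cite{Mackey}: a standard Borel group carrying a probability measure equivalent to all of its left translates is a locally compact Polish group.

For equivalence relations and groupoids, the corresponding theory was built by Hahn \cite{Hahn}, Feldman--Hahn--Moore \cite{FHM}, and Ramsay \cite{Ramsay}. It is an ``almost everywhere'' theory: one fixes a measure on the space of objects, and each conclusion holds once a null set of objects has been thrown away. This paper is about what remains true when nothing may be thrown away.

Let $E$ be a Borel equivalence relation on a standard Borel space $X$. A \defn{complete countable section} for $E$ is a set meeting each class in a nonempty countable set. A \defn{measure class system} on $E$ is a Borel family $(\mu_x)_{x \in X}$ of probability measures on $X$ such that
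\[
\mu_x([x]_E) = 1, \qquad x \mathrel{E} y \implies \mu_x \sim \mu_y,
\]
where $\sim$ means having the same null sets. For instance, the orbits of a locally compact Polish group inherit such a system from Haar measure.

Ramsay \cite{Ramsay} showed that a measure class system yields a complete countable section almost everywhere. In the Borel setting, the basic result is the following, from \cite{K92}.

\begin{introthm}[Kechris]
A Borel equivalence relation $E$ on $X$ has a complete countable Borel section iff
\begin{enumerate}[label=(\alph*)]
\item $X$ is a countable union of Borel sets on each of which $E$ is smooth, and
\item $E$ has a measure class system.
\end{enumerate}
Moreover, such a section exists if $E$ is induced by a Borel action of a locally compact Polish group.
\end{introthm}

Kechris asked whether (a) is redundant, that is, whether Ramsay's theorem has a purely Borel form. See \cite[\S1]{K92}, and the discussion of essentially countable relations in \cite{Kcber}.

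\subsection{Countable sections}

Our first result answers this question. It is proved as Theorem~\ref{thm:section}.

\begin{introthm}[countable sections]\label{intro:section}
A Borel equivalence relation has a complete countable Borel section iff it has a measure class system.
\end{introthm}

Relations with a measure class system are one of the two standard sources of idealistic equivalence relations, the other being Polish group actions; see \cite{K92}, \cite[\S2]{CM}. By Theorem~\ref{intro:section}, up to Borel bireducibility, the first source produces only countable Borel equivalence relations. We can also determine exactly which measure class systems come from Haar measure; see Corollary~\ref{cor:lc}.

\begin{introthm}[orbits of locally compact groups]\label{intro:lc}
For a measure class system $(\mu_x)_x$ on $E$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $E$ is induced by a Borel action of a locally compact Polish group, whose orbit maps carry the Haar measure class to the classes of the $\mu_x$.
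\item For each $x$, either no point or every point of $[x]_E$ is an atom of $\mu_x$.
\end{enumerate}
Moreover, the group may always be taken to be $\mathbb F_\infty \times \T$, the product of the free group on countably many generators with the circle.
\end{introthm}

\subsection{A Mackey--Weil theorem for groupoids}

Let $G$ be a standard Borel groupoid with objects $X$ and source and target maps $\sigma,\tau$. A \defn{quasi-Haar system} on $G$ is a Borel family of probability measures $\nu^x$ on the fibers $\tau^{-1}(x)$ whose null sets are preserved by left translation. This covers both Mackey's hypothesis on a group and measure class systems on equivalence relations.

We call a Polish groupoid \defn{locally proper} if each morphism has a closed neighborhood on which $(\tau,\sigma) : G \to X^2$ is a proper map. For a group this is local compactness. In general it implies that the restriction to every compact set of objects is locally compact. The following combines Theorem~\ref{thm:core}, Proposition~\ref{prop:haar}, and Corollaries~\ref{cor:realiz} and~\ref{cor:char}.

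\begin{introthm}[Mackey--Weil theorem for Borel groupoids]\label{intro:gpd}
For a standard Borel groupoid $G$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $G$ has a quasi-Haar system.
\item $G$ has a Borel Haar system.
\item $G$ has a compatible locally proper Polish groupoid topology, and its orbit equivalence relation has a complete countable Borel section.
\end{enumerate}
Moreover, given $(\nu^x)_x$ as in (i), the Haar system may be chosen equivalent to it on every fiber. The topology may be chosen so that $x \mapsto \nu^x$ is weakly continuous, and so that $G$ restricts to an open groupoid on a $G_\delta$ set of objects which is conull in every orbit.
\end{introthm}

For standard Borel groupoids, this contains Hahn's theorem on Haar measure and Ramsay's theorems on locally compact topologies and countable sections. It also contains Kechris's theorem on locally compact group actions. Finally, Chen \cite[\S1]{Ccomp} has asked whether every Borel groupoid with a suitable invariant family of $\sigma$-ideals on its fibers is Borel equivalent to a Polish group action. We get a positive answer for null ideals; see Corollary~\ref{cor:polgrp}.

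\subsection{Proof strategy: measure quantifiers}

We use the scheme of Chen's proof \cite[\S3.3]{Chen} of the Becker--Kechris topological realization theorem \cite{BK}. One first refines a Polish topology until it is closed under Vaught transforms, without trying to make the algebraic operation continuous. The transforms then generate a \emph{coarser} topology, in which the operation is continuous. Chen's key observation is that this topology is complete for formal reasons: the transform is a quantifier, and a quantifier which preserves open sets is the image map of an open surjection defined on a $G_\delta$ set. He points out in \cite[\S2.6]{Chen} that Borel families of $\sigma$-ideals other than the meager ideal also give quantifiers. We use the null ideal.

Two further ingredients are needed. In \cite{Chen} the acting groupoid is already topological, and this is the source of continuity. Here $G$ has no topology to begin with. We therefore replace ``non-null'' by a numerical version, the total variation distance between translates of measures. This is an $L^1$ form of the use of the regular representation by Weil and Ramsay. Second, closure under the quantifier makes $x \mapsto \nu^x$ continuous, and Prokhorov's theorem then gives local properness.

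For an equivalence relation, local properness implies that two nearby points $x,y$ can never have $\frac12\|\mu_x-\mu_y\| \in [\frac13,\frac23]$. This gap splits each class into countably many closed pieces, and we select one point from each non-null piece. The use of such a gap is familiar from the theory of lacunary sections \cite{K92}, \cite{Grebik}.

\subsection{Organization of paper}

Section~\ref{sec:prelim} collects the classical facts we use, and the measure form of Chen's lemma on quantifiers. Section~\ref{sec:gpd} constructs the topology and the Haar system. Section~\ref{sec:sections} constructs countable sections and finishes the proofs of the theorems above.

\section{Preliminaries}\label{sec:prelim}

\subsection{Topologies and uniformization}

A topology on a standard Borel space is \defn{compatible} if it generates the Borel $\sigma$-algebra. By the Lusin--Suslin theorem, any Polish topology consisting of Borel sets is compatible. A continuous map is \defn{proper} if preimages of compact sets are compact. Proper maps between metrizable spaces are closed.

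\begin{fact}[{\cite[13.1--13.5]{Kcdst}}]\label{f:change}
A compatible Polish topology can be refined to a compatible zero-dimensional Polish topology in which countably many given Borel maps to second-countable spaces are continuous. The union of an increasing sequence of compatible Polish topologies generates a compatible Polish topology.
\end{fact}

\begin{fact}[{Sierpi\'nski; \cite[8.19]{Kcdst}}]\label{f:sierp}
A separable metrizable space which is a continuous open image of a Polish space is Polish.
\end{fact}

\begin{fact}[{\cite[18.7, 18.10, 18.18]{Kcdst}}]\label{f:unif}
Let $X$ be standard Borel, $Z$ be Polish, and $B \subseteq X \times Z$ be Borel. Then $B$ has a Borel projection to $X$ and a Borel uniformization in each of these cases:
\begin{enumerate}[label=(\alph*)]
\item each nonempty section $B_x$ is non-null for $m_x$, where $(m_x)_x$ is a Borel family of probability measures on $Z$;
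\item each $B_x$ is $\sigma$-compact;
\item each $B_x$ is countable, in which case $B$ is a countable union of Borel uniformizations.
\end{enumerate}
\end{fact}

\begin{fact}[{Kuratowski--Ryll-Nardzewski; \cite[12.13]{Kcdst}}]\label{f:krn}
Let $R(x)$, $x \in X$, be nonempty closed subsets of a Polish space, such that $\{x \mid R(x) \cap U \ne \emptyset\}$ is Borel for each open $U$. Then there is a Borel map $s$ with $s(x) \in R(x)$, such that $s(x)$ depends only on the set $R(x)$.
\end{fact}

\subsection{Measures}

Let $Z$ be a standard Borel space, and let $P(Z)$ be the standard Borel space of probability measures on $Z$. Integrals of jointly Borel functions against Borel families of measures are Borel in the parameter \cite[17.25]{Kcdst}; we use this freely.

We write $\|m\|$ for the total variation norm of a finite signed measure, and $am$ for the measure with density $a$ with respect to $m$. For finite positive measures,
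\begin{equation}\label{eq:sing}
m, m' \text{ are not mutually singular} \iff \|m-m'\| < \|m\| + \|m'\|.
\end{equation}
For probability measures, $\frac12\|m-m'\| = \sup_B |m(B)-m'(B)|$.

Let $\A$ be a countable Boolean algebra generating the Borel sets of $Z$. Then $\|m\| = \sup_{U \in \A} (|m(U)| + |m(Z \setminus U)|)$, so the norm of a Borel family of signed measures is a Borel function. Let $\Q[\A]$ be the countable set of rational linear combinations of the characteristic functions $\chi_U$, $U \in \A$. For $m \in P(Z)$, let $L(m) \cong L^1(m)$ be the Banach space of finite signed measures absolutely continuous with respect to $m$. Then
\begin{equation}\label{eq:dense}
\{am \mid a \in \Q[\A]\} \text{ is dense in } L(m).
\end{equation}

\begin{fact}[{\cite[Theorems 2.1 and 5.2]{Bill}}]\label{f:prok}
Let $X,Z$ be Polish and $m_x \in P(Z)$ for $x \in X$. Suppose $x \mapsto m_x(U)$ is lower semicontinuous for each open $U \subseteq Z$. Then $x \mapsto m_x$ is weakly continuous. Hence, by Prokhorov's theorem, for each compact $C \subseteq X$ and $\varepsilon > 0$ there is a compact $K \subseteq Z$ with $m_x(K) > 1-\varepsilon$ for all $x \in C$.
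\end{fact}

\subsection{Measure quantifiers}

\begin{definition}
Let $p : Z \to W$ be a map, with a probability measure $m_w$ on each fiber $p^{-1}(w)$. The \defn{measure quantifier} takes a Borel set $A \subseteq Z$ to
\[
\exists^+_p(A) := \{w \in W \mid m_w(A) > 0\}.
\]
\end{definition}

This operation preserves countable unions, and $\exists^+_p(p^{-1}(B)) = B$. The next lemma is a special case of Chen's results on supports of linear quantifiers \cite[\S2.6]{Chen}. We include the short proof.

\begin{lemma}\label{lem:supp}
Suppose in addition that $Z$ is Polish, $W$ is separable metrizable, $p$ is continuous, and $\exists^+_p(U)$ is open for each $U$ in a countable basis $\mathcal U$ of $Z$. Then
\[
S := \bigcup_{w \in W} \operatorname{supp}(m_w)
\]
is $G_\delta$ in $Z$, and $p|S : S \to W$ is an open surjection. In particular, $W$ is Polish.
\end{lemma}
\begin{proof}
A point $z$ lies in $S$ iff each of its basic neighborhoods is non-null for $m_{p(z)}$. So
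\[
S = \bigcap_{U \in \mathcal U} \bigl( (Z \setminus U) \cup p^{-1}(\exists^+_p(U)) \bigr),
\]
which is $G_\delta$. An open set meets $\operatorname{supp}(m_w)$ iff it is non-null for $m_w$. Hence $p(S \cap U) = \exists^+_p(U)$ for $U \in \mathcal U$, and $p(S) = W$. Now apply Fact~\ref{f:sierp}.
\end{proof}

\section{Groupoids with a quasi-Haar system}\label{sec:gpd}

\subsection{Generalities on groupoids}

Let $G$ be a groupoid with set of objects $X$. We write $g : x \to y$ when $\sigma(g) = x$ and $\tau(g) = y$. The product $gh$ is defined when $\sigma(g) = \tau(h)$, and $1_x$ is the identity at $x$. We put $G^x := \tau^{-1}(x)$, and $G|Y := \sigma^{-1}(Y) \cap \tau^{-1}(Y)$ for $Y \subseteq X$. Two objects lie in the same \defn{orbit} if there is a morphism between them.

In a \defn{standard Borel groupoid}, $G$ and $X$ are standard Borel spaces and the structure maps are Borel. In a \defn{Polish groupoid}, they are Polish spaces and the structure maps are continuous. A Polish groupoid is \defn{open} if $\tau$ is an open map.

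From now on $G$ is standard Borel. Left translation by $g : x \to y$ is a Borel isomorphism $G^x \to G^y$. It induces an isometry $m \mapsto gm$ on finite signed measures.

\begin{definition}
A \defn{quasi-Haar system} on $G$ is a Borel map $x \mapsto \nu^x \in P(G)$ such that $\nu^x(G^x) = 1$ and $g\nu^x \sim \nu^y$ for every $g : x \to y$.

A \defn{Borel Haar system} is a family of measures $\lambda^x$ on $G^x$ with $g\lambda^x = \lambda^y$ for every $g : x \to y$, such that for some Borel $f : G \to (0,\infty)$, the $f\lambda^x$ form a Borel family of probability measures. In that case $(f\lambda^x)_x$ is a quasi-Haar system.
\end{definition}

\begin{example}\label{ex:er}
A Borel equivalence relation $E$ is a groupoid, with $(y,x) : x \to y$. Its quasi-Haar systems are exactly the families $\nu^x = \delta_x \times \mu_x$ for measure class systems $(\mu_x)_x$. Here $(y,x)\nu^x = \delta_y \times \mu_x$.
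\end{example}

\begin{example}\label{ex:action}
Let $G$ have a quasi-Haar system and act in a Borel way on a standard Borel bundle $p : Z \to X$. In the action groupoid, the morphisms with target $z$ correspond bijectively to $G^{p(z)}$, compatibly with left translation. So the action groupoid also has a quasi-Haar system. This applies in particular to actions of locally compact Polish groups.
\end{example}

For the rest of Section~\ref{sec:gpd}, we fix a quasi-Haar system $(\nu^x)_x$ on $G$.

\subsection{Vaught transforms}

Consider the difference map
\[
\theta : G^{[2]} := \{(k,h) \in G^2 \mid \sigma(k) = \sigma(h)\} \longrightarrow G, \qquad \theta(k,h) := kh^{-1}.
\]
Its fiber over $g : x \to y$ is $\{(gh,h) \mid h \in G^x\}$. We equip this fiber with the image of $\nu^x$, which defines a quantifier $\exists^+_\theta$.

\begin{definition}
The \defn{Vaught transform} of Borel sets $U,V \subseteq G$ is
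\[
U * V^{-1} := \exists^+_\theta\bigl(G^{[2]} \cap (U \times V)\bigr)
= \bigl\{ g \bigm| \nu^{\sigma(g)}(\{h \in V \mid gh \in U\}) > 0 \bigr\} \subseteq UV^{-1}.
\]
For bounded Borel $a,b : G \to \R$ and $g : x \to y$, we also put
\[
D_{a,b}(g) := \|a\nu^y - g(b\nu^x)\|, \qquad \ell(g) := \tfrac12 D_{1,1}(g) = \tfrac12\|\nu^y - g\nu^x\|.
\]
\end{definition}

These functions are Borel, and $0 \le \ell < 1$ by \eqref{eq:sing}. Since translations are isometries, we have, for composable $g,h$,
\begin{gather}
D_{a,b}(g^{-1}) = D_{b,a}(g), \qquad D_{a,b}(1_x) = \textstyle\int |a-b| \, d\nu^x, \label{eq:inv}\\
|D_{a,c}(gh) - D_{a,b}(g)| \le D_{b,c}(h). \label{eq:mult}
\end{gather}
Indeed, if $h : x \to y$, the left side of \eqref{eq:mult} is at most $\|g(b\nu^y) - gh(c\nu^x)\| = \|b\nu^y - h(c\nu^x)\|$.

\begin{lemma}\label{lem:vaught}
Let $g : x \to y$, and let $U,V \subseteq G$ be Borel.
\begin{enumerate}[label=(\alph*)]
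\item $g \in U * V^{-1}$ iff $D_{\chi_U,\chi_V}(g) < \nu^y(U) + \nu^x(V)$.
\item If $\nu^y(U) + \nu^x(V) > 1 + \ell(g)$, then $g \in U * V^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By definition, $g \in U * V^{-1}$ iff $g(\chi_V\nu^x)$ gives $U$ positive measure. This measure is absolutely continuous with respect to $\nu^y$. So it gives $U$ positive measure iff it is not singular to $\chi_U\nu^y$. Now use \eqref{eq:sing}.

(b) We have $\nu^x(\{h \mid gh \in U\}) = (g\nu^x)(U) \ge \nu^y(U) - \ell(g) > 1 - \nu^x(V)$.
\end{proof}

\subsection{Topological realization}

\begin{definition}
Let $\cO(X)$ and $\cS$ be compatible zero-dimensional Polish topologies on $X$ and $G$ respectively. Let $\A$ be a countable Boolean algebra of $\cS$-clopen sets forming a basis for $\cS$. We call $(\cO(X),\cS,\A)$ \defn{adapted} if
\begin{enumerate}[label=(A\arabic*)]
\item $\sigma,\tau : (G,\cS) \to X$ are continuous;
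\item $x \mapsto \nu^x(U)$ is continuous for each $U \in \A$;
\item $D_{a,b}$ is $\cS$-continuous for all $a,b \in \Q[\A]$.
\end{enumerate}
\end{definition}

Multiplication is not required to be $\cS$-continuous.

\begin{lemma}\label{lem:adapted}
There is an adapted triple for which $\A$ contains any given countably many Borel subsets of $G$.
\end{lemma}
\begin{proof}
We use Fact~\ref{f:change} to build increasing sequences of compatible zero-dimensional Polish topologies $\cO_n$ on $X$ and $\cS_n$ on $G$, together with increasing countable algebras $\A_n$ of clopen sets forming bases for the $\cS_n$. Begin with the given sets in $\A_0$. Choose $\cO_{n+1}$ to make $x \mapsto \nu^x(U)$ continuous for all $U \in \A_n$. Then choose $\cS_{n+1}$ to make $\sigma,\tau$ continuous into $\cO_{n+1}$, and to make $D_{a,b}$ continuous for all $a,b \in \Q[\A_n]$. The topologies generated by $\bigcup_n \cO_n$ and $\bigcup_n \cS_n$, with $\A := \bigcup_n \A_n$, form an adapted triple.
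\end{proof}

We now prove the main technical result of the paper.

\begin{theorem}\label{thm:core}
Let $(\cO(X),\cS,\A)$ be adapted. Then the sets $U * V^{-1}$, for $U,V \in \A$, form a basis for a topology $\cT \subseteq \cS$. With the topologies $\cT$ and $\cO(X)$:
\begin{enumerate}[label=(\alph*)]
\item $G$ is a Polish groupoid, with its original Borel sets.
\item The map $x \mapsto \nu^x$ is weakly continuous.
\item $\ell$ is continuous, and $(\tau,\sigma)$ is proper on $\{\ell \le r\}$ for each $r < 1$. In particular, $G$ is locally proper.
\item There is a $G_\delta$ set $Y \subseteq X$ such that $\nu^x(\sigma^{-1}(Y)) = 1$ for every $x \in X$, and $G|Y$ is an open Polish groupoid.
\end{enumerate}
\end{theorem}
\begin{proof}
Define $\cT$ to be the coarsest topology making $\sigma$, $\tau$, and all $D_{a,b}$ with $a,b \in \Q[\A]$ continuous. Then $\cT \subseteq \cS$ by (A1) and (A3). We will see below that $\cT$ has the stated basis.

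\emph{The structure maps are continuous.} For inversion and for $x \mapsto 1_x$, this follows from \eqref{eq:inv} and (A2). For multiplication, we need to show that $D_{a,c}(gh)$ is continuous in $(g,h)$, for all $a,c \in \Q[\A]$. Fix a composable pair $(g_0,h_0)$, with $h_0 : x \to y$, and fix $\varepsilon > 0$. By quasi-invariance, $h_0(c\nu^x) \in L(\nu^y)$. So by \eqref{eq:dense}, there is $b \in \Q[\A]$ with $D_{b,c}(h_0) < \varepsilon$. The composable pairs $(g,h)$ satisfying
\[
D_{b,c}(h) < \varepsilon, \qquad |D_{a,b}(g) - D_{a,b}(g_0)| < \varepsilon
\]
form a neighborhood of $(g_0,h_0)$. On it, two applications of \eqref{eq:mult} give $|D_{a,c}(gh) - D_{a,c}(g_0h_0)| < 3\varepsilon$.

\emph{$\cT$ is separable metrizable.} It is induced by countably many maps to Polish spaces, so it suffices to check that these maps separate points. Suppose $g,g' : x \to y$ satisfy $D_{a,b}(g) = D_{a,b}(g')$ for all $a,b \in \Q[\A]$. For each $b$, the elements $g(b\nu^x)$ and $g'(b\nu^x)$ of $L(\nu^y)$ are then at the same distance from every point of a dense set, and so are equal. Thus $k := g^{-1}g'$ fixes $\chi_U\nu^x$ for each $U \in \A$. Evaluating this measure on $G \setminus U$ gives
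\[
\nu^x(\{h \in U \mid kh \notin U\}) = 0.
\]
Since $\A$ is a countable algebra separating points, $kh = h$ for $\nu^x$-almost every $h$. Hence $k = 1_x$ and $g = g'$.

\emph{$\cT$ is Polish.} Give $G^{[2]}$ the topology induced by $\cS \times \cS$. It is a closed subspace by (A1), hence Polish. Since $\cT \subseteq \cS$ is a groupoid topology, $\theta : G^{[2]} \to (G,\cT)$ is continuous. The quantifier $\exists^+_\theta$ takes the basic open sets of $G^{[2]}$ to the sets $U * V^{-1}$ with $U,V \in \A$. These are $\cT$-open by Lemma~\ref{lem:vaught}(a) and (A2). So Lemma~\ref{lem:supp} shows that $\cT$ is Polish. It consists of Borel sets, hence is compatible. This proves (a).

For $W \in \cT$, the set $\theta^{-1}(W)$ is a countable union of basic open sets. So $W = \exists^+_\theta(\theta^{-1}(W))$ is a union of sets $U * V^{-1}$ with $U,V \in \A$. These sets therefore form a basis.

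(b) Every $\cS$-open set, and in particular every $\cT$-open set $W$, is an increasing union of sets in $\A$. By (A2), $x \mapsto \nu^x(W)$ is lower semicontinuous. Apply Fact~\ref{f:prok}.

(c) The function $\ell$ is continuous by the definition of $\cT$. Let $r < 1$, and let $C \subseteq X$ be compact. By Fact~\ref{f:prok}, there is an $\cS$-compact $K \subseteq G$ with $\nu^x(K) > (1+r)/2$ for all $x \in C$. By Lemma~\ref{lem:vaught}(b),
\[
\{\ell \le r\} \cap G|C \subseteq K * K^{-1} \subseteq \theta(G^{[2]} \cap K^2).
\]
The set on the right is $\cT$-compact, and the set on the left is $\cT$-closed, hence compact. Each compact subset of $X^2$ is contained in some $C^2$, so $(\tau,\sigma)$ is proper on $\{\ell \le r\}$. As $\ell < 1$ everywhere, the interiors of these sets cover $G$.

(d) Apply Lemma~\ref{lem:supp} to $\tau : (G,\cT) \to X$ and the measures $\nu^x$. Its hypothesis holds by the proof of (b). We get a $G_\delta$ set $S = \bigcup_x \operatorname{supp}(\nu^x)$ on which $\tau$ is open. Left translation by $h : x \to y$ is a homeomorphism $G^x \to G^y$ preserving null sets, so it preserves supports. Thus $h \in S$ iff $1_x \in S$. In other words, $S = \sigma^{-1}(Y)$ for the $G_\delta$ set $Y := \{x \mid 1_x \in S\}$. Each $\nu^x$ gives $S$ measure $1$. Restricting the open map $\tau : S \to X$ to the preimage of $Y$ shows that $G|Y$ is open.
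\end{proof}

As in \cite{Chen}, the construction also identifies the sets that can be made open.

\begin{corollary}[topological realization]\label{cor:realiz}
$G$ has a topology satisfying Theorem~\ref{thm:core}(a)--(d). For a Borel set $W \subseteq G$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $W$ is open in some compatible Polish groupoid topology.
\item $\theta^{-1}(W)$ is a countable union of sets $G^{[2]} \cap (U_i \times V_i)$, with $U_i,V_i$ Borel.
\item $W$ is a countable union of sets $U_i * V_i^{-1}$, with $U_i,V_i$ Borel.
\end{enumerate}
Moreover, any countably many such $W$ are open in a single topology satisfying (a)--(d).
\end{corollary}
\begin{proof}
Continuity of $\theta$ gives (i)$\implies$(ii), and applying $\exists^+_\theta$ gives (ii)$\implies$(iii). Given countably many sets as in (iii), possibly none, put all of the $U_i,V_i$ into $\A$ using Lemma~\ref{lem:adapted}, and apply Theorem~\ref{thm:core}.
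\end{proof}

When $X$ is a point, this is Mackey's theorem for standard Borel groups. We also recover the almost everywhere result.

\begin{corollary}[{cf.\ \cite{Ramsay}}]
For each $m \in P(X)$, there is an $m$-conull Borel set $X_0 \subseteq X$ such that $G|X_0$ has a compatible locally compact Polish groupoid topology.
\end{corollary}
\begin{proof}
In a topology from Corollary~\ref{cor:realiz}, choose disjoint compact sets $C_n \subseteq X$ whose union $X_0$ is conull. Topologize $X_0$ as the disjoint union of the $C_n$, and $G|X_0$ as the disjoint union of the sets $\tau^{-1}(C_n) \cap \sigma^{-1}(C_{n'})$. The latter are locally compact by Theorem~\ref{thm:core}(c).
\end{proof}

\begin{corollary}\label{cor:polgrp}
$G$ is Borel equivalent to the action groupoid of a Polish group action.
\end{corollary}
\begin{proof}
Let $Y$ be as in Theorem~\ref{thm:core}(d). By Fact~\ref{f:unif}(a), there is a Borel map $x \mapsto h_x \in G^x \cap \sigma^{-1}(Y)$. The functor $(g : x \to y) \mapsto h_y^{-1}gh_x$ is inverse to the inclusion $G|Y \to G$, up to the Borel natural isomorphisms given by the $h_x$. By the main result of \cite{Cgpd}, every open Polish groupoid, and in particular $G|Y$, is Borel equivalent to the action groupoid of a Polish group action.
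\end{proof}

\begin{remark}
The whole of $G$ cannot always be made open. Let $f : B \to \R$ be a Borel map from a standard Borel space, with non-Borel image. On $B \sqcup \R$, let $E$ have the classes $f^{-1}(r) \sqcup \{r\}$, with measures $\delta_r$. In a compatible open Polish groupoid topology on $E$, the set $\tau(\{\sigma \ne \tau\})$ would be open. But its intersection with $\R$ is $f(B)$.
\end{remark}

\subsection{Haar systems}

The passage from quasi-invariance to invariance needs no topology. The following is an everywhere version of the theorem of Hahn \cite{Hahn}.

\begin{proposition}\label{prop:haar}
There is a Borel $u : G \to (0,\infty)$ such that $(u\nu^x)_x$ is a Borel Haar system.
\end{proposition}
\begin{proof}
For $k \in G$, write $\nu_k := k\nu^{\sigma(k)}$, a probability measure equivalent to $\nu^{\tau(k)}$. Choose a Borel function $\rho(k,h) \in (0,\infty)$, defined when $\tau(k) = \tau(h)$, such that $\rho(k,\cdot)$ is a version of $d\nu_k/d\nu^{\tau(k)}$ for every $k$. To get one, take the limit of the ratios of the two measures along a refining sequence of finite partitions generating the Borel sets of $G$. Put $\rho := 1$ wherever this limit does not exist in $(0,\infty)$. This works by the martingale convergence theorem.

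Let $u(h)$ be the least median of $\rho(\cdot,h)$ with respect to $\nu_h$:
\[
u(h) := \inf\bigl\{ r > 0 \bigm| \nu_h(\{k \mid \rho(k,h) \le r\}) \ge \tfrac12 \bigr\} \in (0,\infty).
\]
The infimum may be taken over rational $r$, so $u$ is Borel.

Fix $g : x \to y$. For each $k \in G^x$, we have $\nu_{gk} = g(\rho(k,\cdot)\nu^x)$ and $g\nu^x = \rho(g,\cdot)\nu^y$. Hence
\begin{equation}\label{eq:chain}
\rho(gk,gh) = \rho(k,h)\,\rho(g,gh)
\end{equation}
for $\nu^x$-almost every $h$. By Fubini's theorem, for $\nu^x$-almost every $h$, equation \eqref{eq:chain} holds for $\nu^x$-almost every $k$, and hence for $\nu_h$-almost every $k$. The map $k \mapsto gk$ takes $\nu_h$ to $\nu_{gh}$. Taking least medians in $k$ therefore gives
\[
u(gh) = u(h)\,\rho(g,gh) \quad \text{for $\nu^x$-almost every $h$}.
\]
Thus $g(u\nu^x) = u(g^{-1}\cdot)\,\rho(g,\cdot)\,\nu^y = u\nu^y$. Finally, $f := 1/u$ is as required in the definition of a Borel Haar system.
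\end{proof}

\section{Countable sections}\label{sec:sections}

\subsection{Equivalence relations}

The following is a more precise form of Theorem~\ref{intro:section}.

\begin{theorem}\label{thm:section}
For a Borel equivalence relation $E$ on a standard Borel space $X$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $E$ has a complete countable Borel section $T$.
\item $E$ has a measure class system $(\mu_x)_x$.
\end{enumerate}
Moreover, given $(\mu_x)_x$, we may choose $T$ together with a Borel retraction $q : X \to T$, such that $q(x) \mathrel{E} x$ for all $x \in X$ and $\mu_t(q^{-1}(t)) > 0$ for all $t \in T$.
\end{theorem}
\begin{proof}
(i)$\implies$(ii): By Fact~\ref{f:unif}(c), there are Borel maps $f_n : X \to T$ with $T \cap [x]_E = \{f_n(x) \mid n \in \N\}$. Put $\mu_x := \sum_n 2^{-n-1}\delta_{f_n(x)}$.

(ii)$\implies$(i): Regard $E$ as a groupoid with a quasi-Haar system, as in Example~\ref{ex:er}. Then $(\tau,\sigma)$ is the inclusion $E \subseteq X^2$, and
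\[
\ell(x,y) = \tfrac12\|\mu_x - \mu_y\|.
\]
On each class $[x]_E$ this is a pseudometric. It is separable, because all the measures involved lie in $L(\mu_x)$.

Take the topologies given by Lemma~\ref{lem:adapted} and Theorem~\ref{thm:core}. Proper maps are closed, so by Theorem~\ref{thm:core}(c), both sets
\[
N := \{(x,y) \in E \mid \ell(x,y) \le \tfrac13\}, \qquad
M := \{(x,y) \in E \mid \tfrac13 \le \ell(x,y) \le \tfrac23\}
\]
are closed in $X^2$. The set $M$ misses the diagonal, and $X$ is zero-dimensional and second-countable. Hence there is a countable partition of $X$ into clopen sets $O_n$ with $M \cap O_n^2 = \emptyset$. Put
\[
F := N \cap \bigcup_n O_n^2.
\]
This is a closed, reflexive, symmetric relation contained in $E$. It is also transitive. Indeed, if $x \mathrel{F} y \mathrel{F} z$, then $x,z$ lie in the same $O_n$ and $\ell(x,z) \le \frac23$. Since $(x,z) \notin M$, we get $\ell(x,z) < \frac13$.

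Within one $E$-class and one $O_n$, points in distinct $F$-classes are at $\ell$-distance greater than $\frac13$. By separability, each $E$-class contains only countably many $F$-classes. At least one of them is therefore non-null. So
\[
X' := \{x \in X \mid \mu_x([x]_F) > 0\}
\]
is an $F$-invariant Borel set which meets every $E$-class.

For $x \in X'$, let $R(x) \subseteq X$ be the support of the restriction of $\mu_x$ to $[x]_F$. It is nonempty, and it is contained in $[x]_F$ because that class is closed. It depends only on $[x]_F$, because equivalent measures have the same support. For open $U \subseteq X$,
\[
R(x) \cap U \ne \emptyset \iff \mu_x([x]_F \cap U) > 0,
\]
which is a Borel condition on $x$. By Fact~\ref{f:krn}, there is a Borel map $s : X' \to X'$, constant on $F$-classes, with $s(x) \mathrel{F} x$.

The Borel set $T := \{x \in X' \mid s(x) = x\}$ consists of one point from each non-null $F$-class. So it is a complete countable section for $E$. Use Fact~\ref{f:unif}(c) to extend $s$ to a Borel map $q : X \to T$ with $q(x) \mathrel{E} x$. For $t \in T$, the fiber $q^{-1}(t)$ contains $[t]_F$ and so is non-null.
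\end{proof}

\begin{remark}
The condition $\mu_x \sim \mu_y$ cannot be weakened to ``$\mu_x,\mu_y$ are not mutually singular''. Let $E_1$ be eventual equality on $\R^\N$, and let $x^{(n)}$ be $x$ with its first $n$ entries replaced by $0$. The measures $\mu_x := \sum_n 2^{-n-1}\delta_{x^{(n)}}$ are concentrated on $[x]_{E_1}$, and equivalent points have measures with a common atom. But $E_1$ is not Borel reducible to a countable Borel equivalence relation (see \cite{KL}), so it has no complete countable Borel section.
\end{remark}

\subsection{Locally compact group actions}

To prove Theorem~\ref{intro:lc}, we write $X$ as the product of a section and a circle. Kechris \cite{K94} obtained a similar decomposition for actions of locally compact groups.

A map between sets over $T$ is \defn{over $T$} if it commutes with the maps to $T$. We use Mauldin's parametrization theorem \cite{Mauldin}: if $q : Z \to T$ is a Borel map between standard Borel spaces whose fibers carry a Borel family of nonatomic probability measures, then $Z$ is Borel isomorphic over $T$ to $T \times 2^\N$. The following well-known refinement is a consequence.

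\begin{lemma}[{cf.\ \cite{Mauldin}}]\label{lem:param}
Let $q : Z \to T$ be as above, with nonatomic probability measures $m_t$ on its fibers. Then there is a Borel isomorphism $Z \cong T \times [0,1]$ over $T$ taking each $m_t$ to Lebesgue measure.
\end{lemma}
\begin{proof}
Assume $Z \subseteq [0,1]$. The Borel map $\Phi(z) := (q(z), m_{q(z)}([0,z]))$ takes each $m_t$ to Lebesgue measure on $\{t\} \times [0,1]$. It is injective on the Borel set
\[
Z_1 := \{z \mid m_{q(z)}((z-\varepsilon,z)) > 0 \text{ for all } \varepsilon > 0\},
\]
which is conull in every fiber. It remains to correct $\Phi$ on a set which is null in every fiber.

By Mauldin's theorem, $Z_1 \cong T \times 2^\N \times 2^\N$ over $T$. For each $t$, all but countably many of the slices $\{t\} \times \{c\} \times 2^\N$ are $m_t$-null. Choose one in a Borel way by Fact~\ref{f:unif}(a). This gives a fiberwise null Borel set $Z_0 \subseteq Z_1$ isomorphic over $T$ to $T \times 2^\N$.

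Put $Z_2 := Z_1 \setminus Z_0$. The Borel sets $Z \setminus Z_2$ and $(T \times [0,1]) \setminus \Phi(Z_2)$ are fiberwise null. Each of them contains a copy of $T \times 2^\N$ and embeds into $T \times 2^\N$, over $T$. By the Schr\"oder--Bernstein construction, they are Borel isomorphic over $T$. Combine this isomorphism with $\Phi|Z_2$.
\end{proof}

\begin{corollary}\label{cor:lc}
Conditions (i) and (ii) of Theorem~\ref{intro:lc} are equivalent, and the group may be taken to be $\mathbb F_\infty \times \T$.
\end{corollary}
\begin{proof}
Under (i), the group acts transitively on $[x]_E$ and preserves the $\mu_x$-null sets. This gives (ii).

Assume (ii). Then the Borel set $\{x \mid \mu_x(\{x\}) > 0\}$ is invariant, and on it $E$ has countable classes. By the Feldman--Moore theorem \cite{FM}, every countable Borel equivalence relation is induced by a Borel action of $\mathbb F_\infty$. On this set we use such an action, and let $\T$ act trivially.

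So we may assume that every $\mu_x$ is nonatomic. Take $q : X \to T$ from Theorem~\ref{thm:section}, and let $m_t$ be the normalized restriction of $\mu_t$ to $q^{-1}(t)$. By Lemma~\ref{lem:param}, we may identify $X$ with $T \times \T$ so that $q$ is the projection and each $m_t$ is Haar measure on $\{t\} \times \T$. Let $\mathbb F_\infty$ act on $T$ so as to induce $E|T$, and let $\T$ act on itself by rotation. The product action induces $E$. The orbit map of $x$ carries the Haar measure class to the class of $\sum_{t \in T \cap [x]_E} m_t$, which is the class of $\mu_x$.
\end{proof}

\subsection{Groupoids}

\begin{corollary}[countable sections for groupoids]\label{cor:gpd-section}
Let $G$ be a standard Borel groupoid with a quasi-Haar system. Then its orbit equivalence relation $E$ is Borel and has a complete countable Borel section. The same holds for every Borel action of $G$.
\end{corollary}
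\begin{proof}
Let $\mu_x$ be the image of $\nu^x$ under $\sigma$. Left translation preserves sources, so $x \mathrel{E} y$ implies $\mu_x \sim \mu_y$. If $x,y$ lie in different orbits, these orbits are disjoint analytic sets. A Borel set separating them shows that $\mu_x,\mu_y$ are mutually singular. Hence $E = \{(x,y) \mid \|\mu_x - \mu_y\| < 2\}$ is Borel, and $(\mu_x)_x$ is a measure class system on it. Apply Theorem~\ref{thm:section}. For actions, use Example~\ref{ex:action}.
\end{proof}

\begin{corollary}\label{cor:char}
Conditions (i)--(iii) of Theorem~\ref{intro:gpd} are equivalent.
\end{corollary}
\begin{proof}
(ii)$\implies$(i) holds by definition, and (i)$\implies$(ii) is Proposition~\ref{prop:haar}. Corollaries~\ref{cor:realiz} and~\ref{cor:gpd-section} give (i)$\implies$(iii).

Assume (iii), with section $T$. Countably many closed sets on which $(\tau,\sigma)$ is proper have interiors covering $G$. So the orbit equivalence relation $E$ is $F_\sigma$. Also, the set of morphisms between any two given objects is locally compact Polish, hence $\sigma$-compact. Let $H_t$ be the locally compact group of morphisms $t \to t$.

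We first find a Borel family of probability measures $m_t$ on $H_t$ in the Haar measure class. Fix a countable basis $\mathcal U$ of $G$ closed under finite intersections. Applying Fact~\ref{f:unif}(b) to the sets $H_t \cap U$, for $U \in \mathcal U$, gives Borel maps $t \mapsto d_n(t)$ enumerating a dense subset of $H_t$.

Choose continuous functions $\varphi_i : G \to [0,1]$, $i \in \N$, such that the sets $\{\varphi_i > 0\}$ cover $G$ and $(\tau,\sigma)$ is proper on the support of each $\varphi_i$. Let $i(t)$ be least with $\varphi_{i(t)}(1_t) > 0$, and put
\[
w_t(h) := \sum_n 2^{-n}\varphi_{i(t)}(d_n(t)^{-1}h) \quad \text{for } h \in H_t.
\]
This is Borel in $(t,h)$. On $H_t$, it is continuous, strictly positive, and integrable for left Haar measure. Let $m_t$ be the unique probability measure on $H_t$ such that $w_t^{-1}m_t$ is a left Haar measure.

For any probability measure $m$ on $H_t$, the measure $w_t^{-1}m$ is locally finite. It is therefore left invariant as soon as it is invariant under every $d_n(t)$, and this can be tested on the sets in $\mathcal U$. So $m = m_t$ is a Borel condition on $(t,m) \in T \times P(G)$. A map with Borel graph is Borel, so $t \mapsto m_t$ is Borel.

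Now use Fact~\ref{f:unif}(c) to choose Borel maps $f_n : X \to T$ enumerating $T \cap [x]_E$. Use Fact~\ref{f:unif}(b) to choose morphisms $k_n(x) : f_n(x) \to x$ in a Borel way. Put
\[
\nu^x := \sum_n 2^{-n-1}\, k_n(x)\, m_{f_n(x)}.
\]
A Borel set $B \subseteq G^x$ is $\nu^x$-null iff for every $t \in T$ and every $k : t \to x$, the set $k^{-1}B \cap H_t$ is Haar null. This condition is preserved by left translation. So $(\nu^x)_x$ is a quasi-Haar system.
\end{proof}

\end{document}
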